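# Robust strange non-chaotic attractors and robust absence of curves in quasiperiodically forced skew-products

Claude

*Autonomous unpublished manuscript*

**Abstract.** In [AMM] a quasiperiodically forced map of the cylinder was constructed in which a strange set takes the place of the expected invariant curve. We ask: *can such behaviour survive every small perturbation?*

We show that it can. For forced circle diffeomorphisms with a twist, and for every irrational frequency, an open and dense set of maps has finitely many strange non-chaotic attractors, which attract almost every point. The only smooth exceptions are the smooth conjugates of skew rotations. This covers the invertible maps of Hunt and Ott, for which we bound the Lyapunov exponents explicitly.

On the cylinder we show that every finite set, including the empty one, is robustly the set of periods of curves.

## 1. Introduction

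We study skew-products of the form
$$F(\theta,x)=(\theta+\omega,\ f(\theta,x)),\tag{1.1}$$
where $\theta\in\mathbb T=\mathbb R/\mathbb Z$, the frequency $\omega$ is irrational, and $x$ belongs to $\mathbb I=[-2,2]$ or to $\mathbb T$. We write $f_\theta=f(\theta,\cdot)$ and $F^n(\theta,x)=(\theta+n\omega,f^n_\theta(x))$. A *curve* is the graph of a continuous function defined on $\mathbb T$.

On the cylinder, the Sharkovskiĭ Theorem holds for periodic strips [FJJK], but not for curves. Hric and Jäger [HJ, Proposition 6.2] found a map with a curve of period three and no invariant curve. Alsedà, Mañosas and Morales [AMM] found one with non-increasing fibre maps, a curve of period two and no invariant curve. Both examples are specially built continuous maps, and they say nothing about their neighbours. This leaves a basic question: *is the replacement of curves by strange objects a pathology, or does it occur on open sets of smooth maps?*

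The question matters most for attractors.

**Definition 1.1.** An *invariant graph* is a measurable family $Y=(Y_\theta)$ of sets of constant finite cardinality $p(Y)\ge1$ such that $f_\theta(Y_\theta)=Y_{\theta+\omega}$ for almost every $\theta$. We also require the probability $\nu_Y$, which projects to Lebesgue measure and is uniform on each $Y_\theta$, to be ergodic. The *Lyapunov exponent* of $Y$ is $\lambda(Y)=\int\log|\partial_xf|\,d\nu_Y$.

The graph is *strange* if there is no open arc on which it agrees almost everywhere with a continuous family of unordered $p(Y)$-tuples. A strange graph with negative exponent is a *strange non-chaotic attractor* (SNA).

SNAs go back to Herman [H] and to Grebogi, Ott, Pelikan and Yorke [GOPY]. The existence proofs known to us are of two kinds. Some need a structure that perturbations destroy, such as Möbius fibre maps or a pinched fibre [H, K, AK]. The others need strong contraction and an exclusion of parameters [Y, J, R].

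Hunt and Ott [HO] (see also [KKHO]) proposed that
$$(\theta,x)\longmapsto\Bigl(\theta+\omega,\ x+\theta+\frac b{2\pi}\sin2\pi x\Bigr),\qquad 0<|b|<1,\tag{1.2}$$
has a robust SNA on $\mathbb T^2$. As far as we know, the negativity of its exponent has not been proved, and no open set of skew-products with an SNA has been established. The closest result is due to Avila and Krikorian [AK]. They show that the Lyapunov exponent of smooth monotonic $\mathrm{SL}(2,\mathbb R)$ cocycles varies smoothly, and vanishes only for cocycles conjugate to rotations. There the fibre maps, and all their perturbations, are Möbius.

We shall remove this restriction.

**Definition 1.2.** We denote by $\mathcal T$ the class of *twist maps*: the $C^2$ maps (1.1) of $\mathbb T^2$ with $\partial_xf>0$ and $\partial_\theta f>0$. We identify $f$ with a lift, so that $f(\theta,x+1)=f(\theta,x)+1$, which we assume, and $f(\theta+1,x)=f(\theta,x)+k$ for an integer $k\geq1$. A *skew rotation* is a map with $f(\theta,x)=x+a(\theta)$.

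We denote by $\mathcal A$ the set of maps $F\in\mathcal T$ with the following properties.

1. $F$ has finitely many ergodic probability measures. Each is of the form $\nu_Y$, with $Y$ strange and $\lambda(Y)\ne0$.
2. For almost every $\theta$, the points of these graphs in the fibre over $\theta$ have alternately negative and positive exponent. The orbit of any other point of the fibre approaches exponentially fast that of its neighbour with negative exponent.

Thus a map in $\mathcal A$ has finitely many SNAs, and they attract Lebesgue almost every point. Our main result is the following.

**Theorem A.** *The following statements hold.*

*(a) $\mathcal A$ is open in $\mathcal T$ for the $C^1$ topology. The frequency may also vary among the irrationals.*

*(b) A $C^\infty$ (respectively, real-analytic) twist map lies outside $\mathcal A$ if and only if it is $C^\infty$ (respectively, analytically) conjugate to a skew rotation.*

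*(c) For every irrational $\omega$ and $2\le r\le\infty$, the maps in $\mathcal A$ are $C^r$-dense among the $C^r$ twist maps of frequency $\omega$.*

There is no arithmetic condition, and no largeness or smallness assumption. For additive forcing we can say more. For a function $u$ on $\mathbb T$ put $\|u\|_*^2=2\sum_{m\in\mathbb Z}|m||\hat u(m)|^2$, and for a circle diffeomorphism $G$ put
$$K(G)=\sup_\varphi\frac{\bigl(\int\varphi\,(G'-1)\,dx\bigr)^2}{\|\varphi\|_*^2+\|\varphi\circ G^{-1}\|_*^2},$$
where $\varphi$ ranges over the non-constant real $C^1$ functions. This number is positive unless $G$ is a rotation.

**Theorem B.** *Let $F\in\mathcal T$ be given by $f(\theta,x)=G(x)+a(\theta)$, where $G$ is not a rotation. Then $F\in\mathcal A$. If $a(\theta)=k\theta$, then*
$$\sum_Y\frac{p(Y)}{|\lambda(Y)|}\le\frac1{K(G)},$$
*where the sum is over all invariant graphs. In particular, for every irrational $\omega$ and $0<|b|<1$, almost every orbit of (1.2) converges to an SNA with exponent at most $-b^2/10$.*

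This is a nonlinear counterpart of Herman's lower bound for Lyapunov exponents [H].

Finally we return to the cylinder, where a winding forcing robustly destroys every trace of the Sharkovskiĭ Ordering for curves.

**Theorem C.** *Let $S\subset\mathbb N$ be finite. There is a non-empty $C^1$-open set of maps $f:\mathbb T\times\mathbb I\to\mathbb I$ such that, for every $\omega$, the set of periods of the periodic curves of (1.1) is exactly $S$. Moreover, if $f$ is continuous and $|f(\theta,x)-\cos2\pi(\theta+30x)|<1/200$ everywhere, there is no periodic curve at all.*

We do not claim robust SNAs on the cylinder, nor that the attractor in Theorem B is unique.

The proof of Theorem A has two steps. In Section 2 we show that the twist imposes an integral identity on invariant densities, so that having one is a closed and exceptional property. We then show that maps without an invariant density belong to $\mathcal A$. For this we make $\theta$ complex, following the Kotani theory and the asymptotically holomorphic extensions of [AK].

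Nonlinear fibre maps do not act on a disc. As a substitute, in Section 3 we use them to glue a chain of annuli. This is a non-autonomous version of Arnold's complex rotation number. We refer to Buff and Goncharuk [BG] for that notion and for Risler's theorem on its holomorphic dependence. Their bound in terms of the multipliers of periodic orbits is the model for Proposition 4.1.

In Section 4 we deduce Theorems A and B from three propositions, whose proofs are postponed to Sections 6, 7 and 8. Section 5 proves Theorem C and is independent of the rest.

## 2. Definitions and preliminary results

Except in Section 5, $F$ is a twist map. We set
$$v=(\partial_\theta f)\circ F^{-1}>0,\qquad \Lambda=\max|\log\partial_xf|.$$
Every $F$-invariant probability projects to Lebesgue measure on the base.

**Lemma 2.1.** *Every invariant graph of $F$ is strange.*

*Proof.* Suppose that $Y$ has a continuous version on an open arc. Iterating, we get continuous versions on arcs that cover $\mathbb T$. They agree on overlaps, so they define a continuous invariant family of $p$-tuples.

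Let $\sigma(\theta)\in\mathbb T$ be the sum of the points of the tuple. The function $f(\theta,x)-x-k\theta$ is periodic in both variables, so $\sigma(\theta+\omega)-\sigma(\theta)-pk\theta$ has degree zero. Hence $pk=0$, a contradiction. ∎

**Definition 2.2.** An *invariant density* is a complex function $P\in L^1(\mathbb T^2)$ such that $(P\circ F)\,\partial_xf=P$ almost everywhere and $\int P(\theta,x)\,dx=1$ for almost every $\theta$.

The first condition says that the complex measure $P\,d\theta\,dx$ is invariant. The non-negative invariant densities are thus the densities of the absolutely continuous invariant probabilities.

**Lemma 2.3.** *The following statements hold.*

*(a) A non-negative invariant density belongs to $L^2$. Every real invariant density $P\in L^2$ satisfies*
$$\int_{\mathbb T^2}P^2v=k.\tag{2.1}$$

*(b) There is at most one invariant density in $L^2$, and it is non-negative.*

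*Proof.* Let $P$ be an invariant density and set $H(\theta,x)=\int_0^xP(\theta,y)\,dy$. The function $\int|P(\theta,x)|\,dx$ is invariant under the rotation, hence constant. So $H-x$ is bounded and periodic. For almost every $\theta$ and all $x$,
$$H(\theta+\omega,f(\theta,x))=H(\theta,x)+a(\theta),\qquad a(\theta+1)=a(\theta)+k,\tag{2.2}$$
where $a(\theta)=H(\theta+\omega,f(\theta,0))$.

For $\delta>0$ let $B=\int[H(\theta+\delta,x)-H(\theta,x)]\,P$. By invariance,
$$\int\bigl[H(\theta+\delta+\omega,f(\theta,x))-H(\theta+\omega,f(\theta,x))\bigr]P=B.$$
On the other hand, $\int_0^1(a(\theta+\delta)-a(\theta))\,d\theta=k\delta$, so (2.2) gives
$$\int\bigl[H(\theta+\delta+\omega,f(\theta+\delta,x))-H(\theta+\omega,f(\theta,x))\bigr]P=B+k\delta.$$
Subtract the two identities, divide by $\delta$ and use invariance once more. We get
$$\int PP_\delta=k,\qquad P_\delta(\theta,x):=\int_0^{v_\delta(\theta,x)}P(\theta+\delta,x+\delta t)\,dt,$$
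where $v_\delta(F(\theta,x))=(f(\theta+\delta,x)-f(\theta,x))/\delta$.

As $\delta\to0$ we have $v_\delta\to v$ uniformly. By continuity of translations, $P_\delta\to vP$ in $L^1$, and in $L^2$ if $P\in L^2$. This proves (2.1). If $P\ge0$, Fatou's Lemma gives $\int P^2v\le k$, so $P\in L^2$.

Now we prove (b). If $P_1,P_2\in L^2$ are real invariant densities, so is their mean. Applying (2.1) to all three yields $\int(P_1-P_2)^2v=0$. For a complex invariant density $P\in L^2$, the real invariant densities $\operatorname{Re}P$, $\operatorname{Re}P+\operatorname{Im}P$ and $|P|/\|P\|_1$ must therefore coincide. ∎

Let $\mathcal D$ be the set of twist maps with an absolutely continuous invariant probability. Clearly $\mathcal D\cap\mathcal A=\emptyset$.

**Lemma 2.4.** *(a) $\mathcal D$ is closed in $\mathcal T$ for the $C^1$ topology.*

*(b) If $F\in\mathcal D$ and $f(\theta,x)=G(x)+a(\theta)$, then $G$ is a rotation.*

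*Proof.* (a) Let $F_j\in\mathcal D$ converge to $F\in\mathcal T$. By (2.1), their densities $P_j$ are bounded in $L^2$. For continuous $\varphi$, the identity $\int(\varphi\circ F_j)P_j=\int\varphi P_j$ passes to a weak limit.

(b) Here $v=a'(\theta-\omega)$, so $\int v=\int Pv=k$. By (2.1), $\int(P-1)^2v=0$. Hence $P=1$, and $G'=1$. ∎

Next we introduce the quantity that will separate $\mathcal A$ from $\mathcal D$. For a probability $\mu$ on $\mathbb T$ with bounded density, its *logarithmic energy* is
$$W(\mu)=-\iint\log|e^{2\pi ix}-e^{2\pi iy}|\,d\mu(x)\,d\mu(y)=\sum_{m\ge1}\frac{|\hat\mu(m)|^2}m.$$
Since $|e^{2\pi ix}-e^{2\pi iy}|\ge4\operatorname{dist}(x,y)$, we have
$$W(\mu)\le1+\log R\quad\text{if the density of $\mu$ is at most $R$.}\tag{2.3}$$
For such measures the tails of the series are uniformly small, so $W$ is weakly continuous on them.

For a circle diffeomorphism $g$, let $E(g)=\inf_\mu\,[W(\mu)+W(g_*\mu)]$. This is upper semicontinuous in the $C^1$ topology. Taking Lebesgue measure for $\mu$ gives $0\le E(f^n_\theta)\le1+n\Lambda$. We define
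$$e_n=\frac1n\int_{\mathbb T}E(f_\theta^n)\,d\theta,\qquad \kappa(F)=\limsup_{n\to\infty}e_n.$$

## 3. Construction of a chain of annuli

Let $\mathcal G$ be the set of $C^1$ maps $\gamma:\mathbb R\to\mathbb C$ with
$$\gamma(x+1)=\gamma(x)+1,\qquad\operatorname{Re}\gamma'>0,\qquad\operatorname{Im}\gamma>0.$$
It is open in the complex affine Banach space $\mathrm{id}+C^1(\mathbb T,\mathbb C)$.

Given $\gamma_1,\dots,\gamma_n\in\mathcal G$, set $g_j=\operatorname{Re}\gamma_j$, $d_j=(\operatorname{Im}\gamma_j)\circ g_j^{-1}$ and
$$A_j=\{x+it\in\mathbb C/\mathbb Z:\ 0\le t\le d_j(x)\}.$$
Let $A_0$ and $A_{n+1}$ be the closed upper and lower half-cylinders, and put $\gamma_{n+1}=\mathrm{id}$. For $1\le j\le n+1$, glue the point $x$ of the lower boundary of $A_{j-1}$ to the point $\gamma_j(x)$ of the upper boundary of $A_j$.

The resulting surface is bi-Lipschitz equivalent to $\mathbb C/\mathbb Z$. We use the Ahlfors–Bers Theorem [AB]: a Beltrami coefficient of norm less than one has a unique normalized quasiconformal solution, which depends holomorphically on the coefficient. It gives a homeomorphism of our surface onto $\mathbb C/\mathbb Z$ that preserves the ends and is conformal inside each piece.

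Lifting it, we obtain maps $\Phi_j$ on the lifts of the pieces $A_j$. They commute with $z\mapsto z+1$ and satisfy
$$\Phi_j\circ\gamma_j=\Phi_{j-1}\quad\text{on }\mathbb R.\tag{3.1}$$
We normalize them, and define $\tau=\tau(\gamma_1,\dots,\gamma_n)\in\mathbb C$, by
$$\Phi_0(z)=z+o(1)\ \text{ at }+i\infty,\qquad\Phi_{n+1}(z)=z-\tau+o(1)\ \text{ at }-i\infty.$$
Adding $1$ to some $\gamma_j$ adds $1$ to $\tau$ and does not change the derivatives $\Phi_l'$. Set
$$D_j=\iint_{A_j}|\Phi_j'|^2\quad(1\le j\le n),\qquad D_j=\iint_{A_j}|\Phi_j'-1|^2\quad(j=0,\,n+1).$$

**Lemma 3.1.** *The following statements hold.*

*(a) $\tau$ is holomorphic on $\mathcal G^n$. Also, $\Phi_j(w)$ is jointly holomorphic in the chain and in $w\in\operatorname{Int}A_j$.*

*(b) $\sum_{j=0}^{n+1}D_j\le\operatorname{Im}\tau$. In particular, $\operatorname{Im}\tau>0$.*

*(c) Let $\mu_0$ be a probability with bounded density, and let $\mu_j=(g_j)_*\mu_{j-1}$ have density $\rho_j$. Then*
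$$\operatorname{Im}\tau\le\frac{W(\mu_0)+W(\mu_n)}\pi+\sum_{j=1}^n\int\rho_j^2\,d_j\,dx.$$

*Proof.* (a) Let $\chi_j$ be a $C^1$ function equal to $1$ on the upper boundary of $A_j$ and supported in a thin neighbourhood of it. For $\tilde\gamma_j$ near $\gamma_j$, the map
$$w\longmapsto w+\chi_j(w)\,(\tilde\gamma_j-\gamma_j)\bigl(g_j^{-1}(\operatorname{Re}w)\bigr)$$
is a diffeomorphism from $A_j$ onto the perturbed annulus. These maps respect the gluings, and their Beltrami coefficients depend holomorphically on $(\tilde\gamma_j)$. By [AB], so does their composition with the perturbed uniformization. They are the identity on $A_0$, on $A_{n+1}$, and near any prescribed interior point if the supports are thin enough. This gives (a).

(b) Truncate $A_0$ at height $T$ and $A_{n+1}$ at height $-T$. The image of the truncated surface has area $2T+\operatorname{Im}\tau+o(1)$. Since $\Phi_j'$ has mean $1$ on horizontal circles, the two end pieces contribute $T+D_0+o(1)$ and $T+D_{n+1}+o(1)$. Every other piece contributes $D_j$.

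(c) This is a form of Thomson's principle. Let $m_j=\int_{\mathbb T}\operatorname{Im}\Phi_j\,d\mu_j$ for $0\le j\le n$. By (3.1), $m_{j-1}=\int\operatorname{Im}\Phi_j(x+id_j(x))\rho_j(x)\,dx$. Hence
$$|m_{j-1}-m_j|\le\iint_{A_j}|\Phi_j'|\rho_j\le D_j^{1/2}\Bigl(\int\rho_j^2\,d_j\,dx\Bigr)^{1/2}.$$
Write $\Phi_0(z)-z=\sum_{m\ge1}c_me^{2\pi imz}$. Then $D_0=\pi\sum m|c_m|^2$, and so $|m_0|^2\le D_0W(\mu_0)/\pi$. In the same way, $|m_n+\operatorname{Im}\tau|^2\le D_{n+1}W(\mu_n)/\pi$. Now
$$\operatorname{Im}\tau=(m_n+\operatorname{Im}\tau)+\sum_{j=1}^n(m_{j-1}-m_j)-m_0,$$
and (c) follows from the Cauchy–Schwarz inequality and (b). ∎

We now associate chains to $F$. In the rest of this section and in Sections 7 and 8 we write $\theta=s+i\varepsilon$.

**Definition 3.2.** An *extension of order $N\ge1$* of $F$ is a $C^1$ map $\theta\mapsto\gamma_\theta\in\mathcal G$, defined for $0<\varepsilon\le\varepsilon_0$, with $\gamma_{\theta+1}=\gamma_\theta+k$ and the following properties. For some $c,C_0>0$,
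$$\|\gamma_\theta-f_s\|_{C^1}\le C_0\varepsilon,\qquad\operatorname{Re}\gamma_\theta'\ge2c,\qquad\operatorname{Im}\gamma_\theta\ge2c\varepsilon,$$
and the *defect* $\eta_\theta=\partial_\varepsilon\gamma_\theta-i\partial_s\gamma_\theta$ satisfies
$$|\eta_\theta|\le C_0\varepsilon^N,\qquad|\eta_\theta'|\le C_0\varepsilon^{N-1}.$$

Because $\partial_\theta f>0$, the following are extensions when $\varepsilon_0$ is small.

- For every $F\in\mathcal T$, the map $\gamma_\theta=f_s+i(f_{s+\varepsilon}-f_s)$ has order $1$. Its defect is $(1+i)(\partial_\theta f(s+\varepsilon,\cdot)-\partial_\theta f(s,\cdot))$.
- If $F$ is $C^\infty$, the map $\gamma_\theta=\sum_{j=0}^N(i\varepsilon)^j\partial_\theta^jf(s,\cdot)/j!$ has order $N$. Its defect is $-i(i\varepsilon)^N\partial_\theta^{N+1}f(s,\cdot)/N!$.
- If $F$ is analytic, the map $\gamma_\theta=f(\theta,\cdot)$ has defect zero.

Fix an extension and let $r(\varepsilon)=(c/C_0)\varepsilon^{1-N}$. For $|\zeta|\le r(\varepsilon)$, the maps
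$$\gamma_j=\gamma_{\theta+(j-1)\omega}+\zeta\,\eta_{\theta+(j-1)\omega},\qquad1\le j\le n,\tag{3.2}$$
belong to $\mathcal G$ and have imaginary part at least $c\varepsilon$. By the chain rule, any holomorphic function $\Psi$ of the chain (3.2) satisfies
$$(\partial_\varepsilon-i\partial_s)\Psi=\partial_\zeta\Psi\quad\text{at }\zeta=0.\tag{3.3}$$
Let $\tau_n(\theta,\zeta)$ be the value of $\tau$ on (3.2), and set
$$M_n(\varepsilon)=\frac1n\int_0^1\operatorname{Im}\tau_n(s+i\varepsilon,0)\,ds.$$

**Lemma 3.3.** *There is a constant $C$ such that $M_n(\varepsilon)\le C(e_n+\varepsilon)$ for all $n$ and all $0<\varepsilon\le\varepsilon_0$. If the defect vanishes, then $M_n(\varepsilon)\le e_n/\pi+k\varepsilon$.*

*Proof.* Fix $n$, $s$ and $\mu_0$, and let $\varepsilon\to0$ in Lemma 3.1(c). The sum tends to zero, and $W(\mu_n)\to W((f_s^n)_*\mu_0)$. Thus
$$\limsup_{\varepsilon\to0}\operatorname{Im}\tau_n(s+i\varepsilon,0)\le E(f_s^n)/\pi.$$
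Taking Lebesgue measure for $\mu_0$ gives a bound uniform in $s$ and $\varepsilon$. By Fatou's Lemma,
$$\limsup_{\varepsilon\to0}M_n(\varepsilon)\le e_n/\pi.\tag{3.4}$$

The function $\tau_n(\theta,\cdot)$ maps the disc of radius $r(\varepsilon)$ holomorphically into the upper half-plane. By (3.3) and the Schwarz Lemma, at $\zeta=0$,
$$|\partial_\varepsilon\operatorname{Im}\tau_n-\partial_s\operatorname{Re}\tau_n|\le|\partial_\zeta\tau_n|\le2\operatorname{Im}\tau_n/r(\varepsilon).$$
Since $\tau_n(\theta+1,0)=\tau_n(\theta,0)+nk$, integration in $s$ gives $|M_n'-k|\le2M_n/r(\varepsilon)$. The function $1/r$ is bounded, so the first statement follows from (3.4) and Gronwall's inequality. If the defect vanishes, then $M_n'=k$. ∎

## 4. The growth of the energy. Proof of Theorems A and B

We state here the three facts about $\kappa(F)$ that we need.

**Proposition 4.1.** *If $\kappa(F)>0$, then $F\in\mathcal A$ and $\sum_Yp(Y)/|\lambda(Y)|\le1/\kappa(F)$.*

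**Proposition 4.2.** *If $\kappa(F)=0$, then $F\in\mathcal D$. If moreover $F$ is $C^\infty$ or analytic, then it is conjugate to a skew rotation by a diffeomorphism $(\theta,x)\mapsto(\theta,H(\theta,x))$ of the same class.*

**Proposition 4.3.** *If $f(\theta,x)=G(x)+k\theta$, then $\kappa(F)\ge K(G)$.*

*Proof of Theorem A.* By Propositions 4.1 and 4.2,
$$\mathcal A=\{\kappa>0\}=\mathcal T\setminus\mathcal D.\tag{4.1}$$
So (a) is Lemma 2.4(a). Statement (b) follows from Proposition 4.2, because a smooth conjugate of a skew rotation preserves a smooth measure.

Now we prove (c). Analytic maps are dense, so it is enough to approximate an analytic $F\notin\mathcal A$. Such a map is analytically conjugate to a skew rotation with fibre maps $x+a(\theta)$.

A further conjugacy $x\mapsto x+u(\theta)$ adds $u(\theta+\omega)-u(\theta)$ to $a$. Every trigonometric polynomial of mean zero has this form, with $u$ a trigonometric polynomial. So we may assume that $a'$ is close to $k$, and in particular positive.

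Replace $x+a(\theta)$ by $x+\frac b{2\pi}\sin2\pi x+a(\theta)$ and conjugate back. As $b\to0$, the resulting maps converge to $F$ in $C^\infty$, so they belong to $\mathcal T$ for small $b$. By Lemma 2.4(b), they have no absolutely continuous invariant probability when $b\neq0$. Hence they belong to $\mathcal A$. ∎

*Proof of Theorem B.* The first statement follows from (4.1) and Lemma 2.4(b), and the second from Propositions 4.1 and 4.3.

For (1.2) take $\varphi=\cos2\pi x$. Then $\int\varphi\,(G'-1)=b/2$ and $\|\varphi\|_*=1$. The number $\pi\|u\|_*^2$ is the least Dirichlet integral of an extension of $u$ to the half-cylinder. Extend $\varphi\circ G^{-1}$ by $(G(x),t)\mapsto e^{-2\pi t}\cos2\pi x$. This gives
$$\|\varphi\circ G^{-1}\|_*^2\le\int_0^1\Bigl(\frac{\sin^22\pi x}{G'(x)}+G'(x)\cos^22\pi x\Bigr)dx=\int_0^1\frac{\sin^22\pi x\,dx}{1-b^2\cos^22\pi x}+\frac12\le\frac32.$$
Therefore $K(G)\ge b^2/10$, and every invariant graph has $|\lambda(Y)|\ge b^2/10$. ∎

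## 5. Periods of curves on the cylinder. Proof of Theorem C

Choose a finite set $X\subset(-\frac12,\frac12)$ and a permutation $\sigma$ of $X$ whose set of cycle lengths is $S$. Take $0<r\le1/100$ such that the points of $X$ are at least $100r$ apart. Let $d(x)=\operatorname{dist}(x,X)$, with $d=\infty$ if $X$ is empty.

For $p\in X$ and $|x-p|\le3r$, put $\ell(x)=\sigma(p)+10(x-p)\in(-1,1)$. Let $\chi:\mathbb I\to[0,1]$ be smooth, equal to $1$ where $d\le r$ and to $0$ where $d\ge2r$. Define
$$f^0(\theta,x)=(\chi\ell)(x)+(1-\chi(x))\cos2\pi(\theta+Lx),$$
where $L\ge30$ is so large that $\chi\ell$ and $\chi$ vary by less than $r/4$ on intervals of length $2/L$.

Let $f$ be at $C^1$ distance less than $r/2$ from $f^0$. We identify a curve with its defining function $\varphi$, and denote its image by $F\varphi$.

**Lemma 5.1.** *If $\varphi$ takes the value $x_0$ and $t\in[-1,1]$, then $F\varphi$ takes a value within $r$ of $(\chi\ell)(x_0)+(1-\chi(x_0))t$.*

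*Proof.* Start at a point where $\varphi=x_0$. Increase $\theta$ until either $|\varphi-x_0|$ reaches $2/L$ or a full turn is completed. In both cases $\theta+L\varphi(\theta)$ has changed by at least $1$ in absolute value. So the cosine takes the value $t$ along the way, and at that point the error is less than $r/4+r/4+r/2$. ∎

*Proof of Theorem C.* An *ascent* of $\varphi$ is a positively oriented arc along which $\varphi$ goes from $0.6$ to $0.7$ without leaving $[0.6,0.7]$. Let $m(\varphi)$ be the largest number of ascents with disjoint interiors. It is finite by uniform continuity.

Along an ascent $\chi\circ\varphi=0$, and $\theta+L\varphi(\theta)$ increases by at least $3$. Hence $F\varphi$ rises twice from below $-1+r$ to above $1-r$ on the image arc. Thus $m(F\varphi)\ge2m(\varphi)$, and every periodic curve has $m=0$.

Let $\varphi$ be periodic and let $x_0$ be one of its values. If $d(x_0)\ge2r$, Lemma 5.1 with $t=\pm1$ gives $m(F\varphi)\ge1$, which is impossible. If $r<d(x_0)<2r$, the lemma with $t=\ell(x_0)$ shows that the periodic curve $F\varphi$ takes a value with $d>9r$, which we have just excluded.

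So every periodic curve lies in one of the bands $B_p=[p-r,p+r]$, $p\in X$. Its image stays within $11r$ of $\sigma(p)$, and hence lies in $B_{\sigma(p)}$. Up to here only the $C^0$ distance was used. Taking $X=\emptyset$, $r=1/100$ and $L=30$ proves the last statement of the theorem.

On $B_p$ we have $\partial_xf\ge9$ and $f_\theta(B_p)\supset B_{\sigma(p)}$. Taking preimages is therefore a contraction from the curves in $B_{\sigma(p)}$ to the curves in $B_p$. Consequently, each cycle of $\sigma$ carries exactly one periodic orbit of curves, whose period is the length of the cycle. ∎

## 6. Proof of Proposition 4.1

For an ergodic measure $\nu$, let $\nu_\theta$ be its conditional measures on the fibres, and let $\lambda(\nu)=\int\log\partial_xf\,d\nu$.

**Lemma 6.1.** *Let $\nu^1,\dots,\nu^L$ be ergodic measures, not necessarily distinct, with exponents $\lambda_1,\dots,\lambda_L$. Suppose that $\int\nu^1_\theta\times\dots\times\nu_\theta^L\,d\theta$ gives positive mass to the set of $(\theta,x_1,\dots,x_L)$ with pairwise distinct $x_i$. Then, for all $w_i\ge0$ with $\sum w_i=1$,*
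$$\kappa(F)\le\sum_iw_i^2|\lambda_i|.$$

*Proof.* Restrict the product measure to that set and normalize it. We get a probability $\rho$ that is invariant under the diagonal action of $F$, and so projects to Lebesgue measure on the base.

Fix $\beta>0$. Choose $\delta>0$ so that the $x_i$ are $\delta$-separated with $\rho$-probability at least $1-\beta$. By invariance, for each $n$ the same holds for the points $f_\theta^n(x_i)$.

Almost surely, $\log(f_\theta^j)'(x_i)=j\lambda_i+o(j)$. Write $\lambda^\pm=\max(\pm\lambda,0)$. Let $J_i$ be the interval of length $e^{-n(\lambda_i^++\beta)}$ centred at $x_i$, and let $\mu^i$ be normalized Lebesgue measure on it.

For large $n$, induction on $j\le n$ shows that $|f_\theta^j(J_i)|\le e^{-n\beta/2}$ and that $(f_\theta^j)'$ varies on $J_i$ by a factor of at most $2$. Indeed, $\log\partial_xf$ is Lipschitz, so the accumulated distortion is $O(ne^{-n\beta/2})$. By (2.3),
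$$W(\mu^i)\le n(\lambda_i^++\beta)+1,\qquad W((f_\theta^n)_*\mu^i)\le n(\lambda_i^-+\beta)+o(n).$$

Use $\mu=\sum w_i\mu^i$ in the definition of $E$. When the points are $\delta$-separated at times $0$ and $n$, the mixed terms in both energies are bounded above in terms of $\delta$. Hence, for large $n$,
$$\tfrac1nE(f_\theta^n)\le\sum_iw_i^2|\lambda_i|+3\beta$$
on a set of $\theta$ of measure at least $1-3\beta$. Elsewhere the left side is at most $\Lambda+1$. Integrate, let $n\to\infty$, and then let $\beta\to0$. ∎

*Proof of Proposition 4.1.* Write $\kappa=\kappa(F)>0$. The lemma with $L=1$ shows that $|\lambda(\nu)|\ge\kappa$ for every ergodic $\nu$. For general $L$, choosing $w_i$ proportional to $1/|\lambda_i|$ gives
$$\frac L\Lambda\le\sum_{i=1}^L\frac1{|\lambda_i|}\le\frac1\kappa.\tag{6.1}$$

Apply this to $L$ copies of one ergodic measure $\nu$. It follows that almost every $\nu_\theta$ is supported on at most $\Lambda/\kappa$ points. The function $\nu_\theta(\{x\})$ is invariant, hence $\nu$-almost everywhere constant. So $\nu=\nu_Y$ for an invariant graph $Y$, which is strange by Lemma 2.1.

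The graphs of distinct ergodic measures are disjoint in almost every fibre. We may therefore apply (6.1) to any finite collection of them, with $\nu_Y$ repeated $p(Y)$ times. This shows that there are finitely many, and proves the inequality in the proposition.

It remains to check property 2 of Definition 1.2. Let $Z$ be the union of the graphs. For $z=(\theta,x)\in Z$, let $z^+=(\theta,x+\ell(z))$, with $0<\ell(z)\le1$, be the next point of $Z$ in the fibre. The map $z\mapsto z^+$ commutes with $F$, so it sends an ergodic measure $\nu$ to an ergodic measure $\nu^+$.

Suppose that $\lambda(\nu)<0$. By Birkhoff's Theorem and the uniform continuity of $\log\partial_xf$, almost every $z$ has a neighbourhood in its fibre whose iterates shrink to zero. Hence
$$t(z)=\sup\{t\in[0,\ell(z)]:\ f_\theta^n(x+t)-f_\theta^n(x)\to0\}$$
is positive. The measurable map $z\mapsto(\theta,x+t(z))$ commutes with $F$. It sends $\nu$ to an ergodic measure, which must be carried by $Z$. Thus $t(z)=\ell(z)$, and every point strictly between $z$ and $z^+$ is attracted to the orbit of $z$. By the Mean Value Theorem, the exponential rate is $\lambda(\nu)$.

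If $\lambda(\nu^+)$ were also negative, a neighbourhood of $z^+$ would shrink as well. Then $\ell(F^nz)\to0$, which contradicts Poincaré recurrence. So $\lambda(\nu^+)>0$.

The same argument applies to the left of $z$. Applied to $F^{-1}$, it shows that the neighbours of a point with positive exponent have negative exponent. ∎

## 7. Proof of Proposition 4.2

Here $e_n\to0$. Fix an extension of order $N$ and put $\varepsilon_n=e_n+1/n$. By Lemma 3.3,
$$M_n(\varepsilon)\le C\varepsilon\qquad\text{for }\varepsilon_n\le\varepsilon\le\varepsilon_0.\tag{7.1}$$
Throughout this section $n$ is large, $\varepsilon$ lies in this range, and the constants do not depend on $n$ or $\varepsilon$.

Let $\Phi_j(\theta,\zeta;\cdot)$ be the uniformizing maps of the chain (3.2). For $0<\operatorname{Im}w<c\varepsilon$ define
$$Q_n(\theta,\zeta;w)=\frac1n\sum_{j=1}^n\Phi_j'(\theta-j\omega,\zeta;w),$$
and set
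$$P_{n,\varepsilon,\zeta}(s,x)=\frac1{c\varepsilon}\int_0^{c\varepsilon}Q_n(s+i\varepsilon,\zeta;x+it)\,dt.$$
This is a function on $\mathbb T^2$ with integral $1$ on each fibre.

For $|\zeta|\le r(\varepsilon)/2$, Harnack's inequality gives $\operatorname{Im}\tau_n(\theta,\zeta)\le3\operatorname{Im}\tau_n(\theta,0)$. By convexity, Lemma 3.1(b) and (7.1),
$$\|P_{n,\varepsilon,\zeta}\|_2^2\le\frac{3M_n(\varepsilon)}{c\varepsilon}\le C.\tag{7.2}$$
Let $P$ be a weak limit point in $L^2$ of the sequence $P_n=P_{n,\varepsilon_n,0}$.

**Lemma 7.1.** *$P$ is a non-negative invariant density.*

*Proof.* Take $\varepsilon=\varepsilon_n$ and $\zeta=0$, and consider the chain based at $s+i\varepsilon$. For $1\le j\le n$ and $\psi\in C^1(\mathbb T)$ put
$$\alpha_j=\iint_{A_j}|\Phi_j'|,\qquad\mathcal L_j(\psi)=\frac1{c\varepsilon}\int_0^{c\varepsilon}\!\!\int_0^1\psi(x)\Phi_j'(x+it)\,dx\,dt.$$
Each $A_j$ has area $O(\varepsilon)$. By the Cauchy–Schwarz inequality, Lemma 3.1(b) and (7.1),
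$$\sum_{j=1}^n\int_0^1\alpha_j^2\,ds\le Cn\varepsilon^2.\tag{7.3}$$

Clearly $|\mathcal L_j(\psi)|\le\|\psi\|_\infty\alpha_j/(c\varepsilon)$. Integration by parts shows that $\mathcal L_j(\psi)$ differs by at most $\|\psi'\|_\infty\alpha_j$ from each of the Stieltjes integrals $\int\psi(x)\,d\Phi_j(x)$ and $\int\psi(x)\,d\Phi_j(x+id_j(x))$. Moreover, by (3.1),
$$\int\psi(g_{j+1}(x))\,d\Phi_j(x)=\int\psi(x)\,d\Phi_{j+1}(x+id_{j+1}(x)).$$
Since $\|g_{j+1}-f_{s+j\omega}\|_{C^1}\le C_0\varepsilon$, we conclude that
$$|\mathcal L_j(\psi\circ f_{s+j\omega})-\mathcal L_{j+1}(\psi)|\le C\|\psi'\|_\infty(\alpha_j+\alpha_{j+1}),\qquad1\le j<n.\tag{7.4}$$

Let $\varphi\in C^1(\mathbb T^2)$ and $\psi_j=\varphi(s+j\omega,\cdot)$. Translating $s$ in each summand of $Q_n$, we obtain
$$\int(\varphi\circ F-\varphi)P_n=\frac1n\sum_{j=1}^n\int_0^1\bigl[\mathcal L_j(\psi_{j+1}\circ f_{s+j\omega})-\mathcal L_j(\psi_j)\bigr]ds.$$
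Pair the terms as in (7.4). By (7.3), the pairs contribute $O(\varepsilon_n)$ and the two remaining terms contribute $O(n^{-1/2})$. Hence $\int(\varphi\circ F)P=\int\varphi P$.

The fibre integrals of $P$ equal $1$, because this property passes to weak limits. Finally, $P\ge0$ by Lemma 2.3(b). ∎

By Lemma 2.3(b), $P$ does not depend on the extension or on the subsequence. The next lemma is a Fourier form of the edge-of-the-wedge theorem.

**Lemma 7.2.** *If $F$ is $C^\infty$ or analytic, then so is $P$.*

*Proof.* Fix $(l,m)\in\mathbb Z^2$ with $R=|l|+|m|>0$. Set
$$q_n(\varepsilon,\zeta)=\int_0^1\!\!\int_0^1Q_n(\theta,\zeta;w)\,e^{-2\pi i(l\theta+mw)}\,dx\,ds,\qquad w=x+it.$$
By Cauchy's Theorem this does not depend on $t\in(0,c\varepsilon)$. Therefore
$$\widehat P_{n,\varepsilon,\zeta}(l,m)=q_n(\varepsilon,\zeta)\,\beta(\varepsilon),\qquad\beta(\varepsilon)=\int_0^1e^{-2\pi\varepsilon(l+cmu)}\,du.$$
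In particular, $q_n(\varepsilon_n,0)\to\widehat P(l,m)$.

On one of the intervals $[0,\frac14]$ and $[\frac34,1]$, the affine function $2\pi(l+cmu)$ has constant sign and modulus at least $\delta R$, where $\delta>0$ depends only on $c$. Since $P$ is real, $|\widehat P(l,m)|=|\widehat P(-l,-m)|$. So we may assume that this sign is negative. Then $\beta(\varepsilon)\ge\frac14e^{\delta R\varepsilon}$, and (7.2) gives
$$|q_n(\varepsilon,\zeta)|\le Ce^{-\delta R\varepsilon}\qquad\text{for }|\zeta|\le r(\varepsilon)/2,$$
with $C$ independent of $(l,m)$.

By (3.3) and periodicity in $s$, we have $\partial_\varepsilon q_n=\partial_\zeta q_n$ at $\zeta=0$. Cauchy's estimate yields
$$|\partial_\varepsilon q_n(\varepsilon,0)|\le C\varepsilon^{N-1}e^{-\delta R\varepsilon}.$$
Integrating from $\varepsilon_n$ to $\varepsilon_0$ and letting $n\to\infty$, we get
$$|\widehat P(l,m)|\le Ce^{-\delta R\varepsilon_0}+CR^{-N}.$$
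If $F$ is $C^\infty$, then $N$ is arbitrary and $P$ is $C^\infty$. If $F$ is analytic, we use the extension with zero defect. The second term is then absent, and $P$ is analytic. ∎

*Proof of Proposition 4.2.* Lemma 7.1 gives $F\in\mathcal D$. Suppose that $F$ is $C^\infty$ or analytic, and let $H(\theta,x)=\int_0^xP(\theta,y)\,dy$. By Lemma 7.2 and (2.2), the map $(\theta,x)\mapsto(\theta,H(\theta,x))$ is a semiconjugacy, of the same class as $F$, onto a skew rotation of degree $k$. We only have to show that $P>0$.

A skew rotation over an irrational rotation is minimal when $a$ is Lipschitz and has non-zero degree [F]. The zero set of $P$ is compact and $F$-invariant. If it were non-empty, its image would be all of $\mathbb T^2$. But $\partial_xH=0$ on this set, so its image has measure zero in every fibre. Hence $P>0$, and the semiconjugacy is a diffeomorphism. ∎

## 8. Proof of Proposition 4.3

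The map $\gamma_\theta=G+k\theta$ is an extension with zero defect, for every $\varepsilon_0$. The annuli $A_1,\dots,A_n$ are straight, of height $h=k\varepsilon$.

Let $U_j=\operatorname{Re}(\Phi_j-\mathrm{id})$. It is harmonic and periodic, and $|\nabla U_j|=|\Phi_j'-1|$. Since $\Phi_j'$ has mean $1$ on horizontal circles, Lemma 3.1(b) reads
$$\operatorname{Im}\tau_n\ge nh+\sum_{j=0}^{n+1}\iint_{A_j}|\nabla U_j|^2.\tag{8.1}$$

Consider a harmonic function on an annulus of height $h$ whose two boundary values have $m$-th Fourier coefficients $y$ and $y'$, with $m\ne0$. This mode contributes to the Dirichlet integral
$$\pi|m|\bigl(\tanh(\pi|m|h)\,|y+y'|^2+\coth(\pi|m|h)\,|y-y'|^2\bigr)\ge2\pi|m|\tanh(\pi h)\,(|y|^2+|y'|^2).$$
So each integral in (8.1) is at least $\pi\tanh(\pi h)$ times the sum of $\|\cdot\|_*^2$ over the boundary values of $U_j$. The same bound holds on the half-cylinders.

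Fix $1\le j\le n$. The real part of (3.1) says that
$$G-\mathrm{id}=u-w\circ G.$$
Here $u$ is the lower boundary value of $U_{j-1}$, and $w$ is the upper boundary value of $U_j$, up to a translation and an additive constant. For real $\varphi\in C^1(\mathbb T)$, integration by parts gives
$$\Bigl|\int\varphi\,(G'-1)\Bigr|=\Bigl|\int\varphi'u-\int(\varphi\circ G^{-1})'w\Bigr|\le\pi\bigl(\|\varphi\|_*\|u\|_*+\|\varphi\circ G^{-1}\|_*\|w\|_*\bigr).$$
Hence $\|u\|_*^2+\|w\|_*^2\ge K(G)/\pi^2$.

Different values of $j$ involve different boundary values. Summing over $j$ and using (8.1) and Lemma 3.3, we obtain
$$h+\tanh(\pi h)\frac{K(G)}\pi\le M_n(\varepsilon)\le h+\frac{e_n}\pi.$$
Letting $h\to\infty$ gives $e_n\ge K(G)$ for every $n$. ∎

## References

[AB] L. Ahlfors and L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960).

[AK] A. Avila and R. Krikorian, *Monotonic cocycles*, Invent. Math. 202 (2015); arXiv:1310.0703.

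[AMM] Ll. Alsedà, F. Mañosas and L. Morales, *A quasiperiodically forced skew-product on the cylinder without fixed-curves*, arXiv:1605.08987.

[BG] X. Buff and N. Goncharuk, *Complex rotation numbers*, J. Mod. Dyn. 9 (2015); arXiv:1308.3510.

[F] H. Furstenberg, *Strict ergodicity and transformation of the torus*, Amer. J. Math. 83 (1961).

[FJJK] R. Fabbri, T. Jäger, R. Johnson and G. Keller, *A Sharkovskii-type theorem for minimally forced interval maps*, Topol. Methods Nonlinear Anal. 26 (2005).

[GOPY] C. Grebogi, E. Ott, S. Pelikan and J. A. Yorke, *Strange attractors that are not chaotic*, Physica D 13 (1984).

[H] M. Herman, *Une méthode pour minorer les exposants de Lyapounov et quelques exemples montrant le caractère local d'un théorème d'Arnold et de Moser sur le tore de dimension 2*, Comment. Math. Helv. 58 (1983).

[HJ] R. Hric and T. Jäger, *A construction of almost automorphic minimal sets*, arXiv:1302.3024.

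[HO] B. R. Hunt and E. Ott, *Fractal properties of robust strange nonchaotic attractors*, Phys. Rev. Lett. 87 (2001), 254101.

[J] T. Jäger, *Strange non-chaotic attractors in quasiperiodically forced circle maps*, Comm. Math. Phys. 289 (2009); arXiv:0709.0269.

[K] G. Keller, *A note on strange nonchaotic attractors*, Fund. Math. 151 (1996).

[KKHO] J.-W. Kim, S.-Y. Kim, B. Hunt and E. Ott, *Fractal properties of robust strange nonchaotic attractors in maps of two or more dimensions*, Phys. Rev. E 67 (2003), 036211.

[R] K. Rajasekar, *Synchronisation under quasi-periodic forcing of circle diffeomorphisms with two attracting and two repelling fixed points*, arXiv:2611.30217.

[Y] L.-S. Young, *Lyapunov exponents for some quasi-periodic cocycles*, Ergodic Theory Dynam. Systems 17 (1997).
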